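# The motion of the zero-range condensate in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** The zero-range process with rates $1+b/j+O(j^{-2})$ condenses at finite density when $b>2$. We prove that the rescaled position of the condensate converges to an explicit Lévy process. This holds for every $b>2$, every supercritical density, every dimension and every finite-range jump law, reversible or not. It was previously known only for $b>20$ and symmetric nearest-neighbour jumps in one dimension. For symmetric jumps we also determine the spectral gap, including its constant.

## 1. Introduction

### 1.1 The model

Let $V=(\mathbb Z/L\mathbb Z)^d$ and $n=L^d$. Let $p$ be a finitely supported probability on $\mathbb Z^d\setminus\{0\}$ whose support generates the group $\mathbb Z^d$. Put $v=\sum zp(z)$ and $\Sigma=\sum zz^{T}p(z)$. Assume that $g(0)=0$, that $g(j)>0$ for $j\ge1$, and that
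$$g(j)=1+b/j+O(j^{-2}),\qquad b>2 .$$
The zero-range process on $\Omega=\{\eta\in\mathbb N_0^V:\sum_x\eta_x=N\}$ has generator
$$\mathcal Lf(\eta)=\sum_{x,y}g(\eta_x)p(y-x)\,[f(\eta-1_x+1_y)-f(\eta)].$$

Let $\nu$ be the probability with $\nu(j)\propto1/(g(1)\cdots g(j))$. Then $\nu(j)\sim\mathfrak a j^{-b}$ for some $\mathfrak a>0$, and $\nu$ has a finite mean $\rho_c$. We also write $\nu$ for products of this law. The invariant measure is $\mu(\eta)=\nu(\eta)/Z$, where $Z=\nu(\Omega)$.

Throughout, $L\to\infty$ and $N/n\to\rho>\rho_c$. Under $\mu$, one site then holds about $M=N-\rho_cn$ particles [1]. This site is the *condensate*.

### 1.2 Previous results

Godrèche and Luck [7] predicted in 2005, from a Markovian ansatz and simulations, that the condensate makes non-local jumps at Poissonian times. For all $b>2$ their time scale is $L^b$ on the totally asymmetric ring and $L^{b+1}$ on the symmetric ring.

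For a *fixed* number of sites and $N\to\infty$, the motion was determined by Beltrán and Landim [3], Landim [9] and Seo [11]. Bovier and Neukirch [4] estimated exit rates when both the volume and the density diverge.

At fixed density, the best result I know of is due to Armendáriz, Grosskinsky and Loulakis [2]. They prove convergence to a Lévy process for $d=1$, $p(\pm1)=\frac12$, $g(j)=(j/(j-1))^b$ and $b>20$. They describe the restriction on $b$ as technical.

### 1.3 New results

Let $\hat p(q)=\sum p(z)e^{iq\cdot z}$ and $\psi=\operatorname{Re}\frac1{1-\hat p}$. Let $\bar\psi$ be the average of $\psi$ over $[-\pi,\pi]^d$. Let $B(t)=t(1-t)$ on $[0,1]$, extended periodically. Define a scale $\bar c$ and a function $\gamma$ on $\mathbb T^d=(\mathbb R/\mathbb Z)^d$ as follows.

| Case | Condition | $\bar c$ | $1/\gamma(u)$ |
|---|---|---|---|
| A | $d=1$, $v=0$ | $1/L$ | $2B(u)/\Sigma$ |
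| B | $d=2$, $v=0$ | $1/\log L$ | $2/(\pi\sqrt{\det\Sigma})$ |
| C | $d=2$, $v\ne0$, $v\perp m_0$ for a primitive $m_0\in\mathbb Z^2$ | $1$ | $2\bar\psi+2B(m_0\cdot u)/(m_0\cdot\Sigma m_0)$ |
| D | all other cases | $1$ | $2\bar\psi$ |

Set
$$\theta=\frac{n^b}{\bar c},\qquad I_b=\int_0^1t^b(1-t)^b\,dt,\qquad \Lambda=\frac{\mathfrak a}{I_b(\rho-\rho_c)^{b+1}} .$$
Let $\mathcal Y$ be the pure-jump Lévy process on $\mathbb T^d$, started at $0$, with jump measure $\Lambda\gamma(u)\,du$. Thus $E e^{2\pi im\cdot\mathcal Y_t}=e^{-t\lambda(m)}$, where
$$\lambda(m)=\Lambda\int\gamma(u)(1-\cos2\pi m\cdot u)\,du .$$

Let $\eta(t)$ be the process with generator $\theta\mathcal L$. Let $X(\eta)$ and $Y(\eta)$ be the most and second most occupied sites, with ties broken arbitrarily.

Fix any sets $\mathcal W\subset\Omega$, the *wells*, such that $\mu(\mathcal W)\to1$ and $\max_{\mathcal W}\eta_Y=o(n)$. As in [2, 3], we delete the time spent outside the wells:
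$$\mathsf T(t)=\inf\Big\{s:\int_0^s1_{\mathcal W}(\eta(r))\,dr>t\Big\},\qquad \hat X_t=X(\eta(\mathsf T(t))).$$

**Theorem 1.** There are sets $\mathcal S\subset\mathcal W$ with $\mu(\mathcal S)\to1$ such that the following hold for every sequence of initial configurations in $\mathcal S$.

1. The expected time spent outside $\mathcal W$ during any bounded interval tends to $0$. The process $(\hat X_t-\hat X_0)/L$ converges in law to $\mathcal Y$ in the Skorokhod topology.
2. Outside case A, the first jump time of $\hat X$ converges in law to an exponential variable of rate $\lambda_\infty=\Lambda\int\gamma$.

Moreover, if $\eta(0)$ has law $\mu$, the finite-dimensional distributions of $(X(\eta(t))-X(\eta(0)))/L$ converge to those of $\mathcal Y$.

**Theorem 2.** If $p$ is symmetric, the spectral gap of $-\mathcal L$ satisfies
$$\theta\cdot\mathrm{gap}\to\lambda_*:=\min_{m\neq0}\lambda(m)=\begin{cases}\Lambda\Sigma\int_0^{2\pi}\frac{1-\cos t}{t}\,dt,&d=1,\\ \Lambda\gamma,&d\ge2.\end{cases}$$
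For some constant $C$, at most $n$ eigenvalues of $-\theta\mathcal L$ lie below $n^{b-2}/C$.

For example, take $g(j)=1+b/j$ on the totally asymmetric ring. Then $\gamma=1$ and $\mathfrak a=(b-1)\Gamma(b)$. The lifetime of the condensate is asymptotically exponential with scale
$$\frac{b\,\Gamma(b+1)}{(b-1)\Gamma(2b+2)}(\rho-\rho_c)^{b+1}L^b ,$$
which is exactly formula (5.5) of [7]. Case C shows that the jumps of a driven condensate in two dimensions need not be uniform.

Two differences from [2] should be noted. That paper allows every initial configuration in its wells, whereas Theorem 1 excludes a set of vanishing measure. Also, the rate displayed in its arXiv version is twice ours; the two agree if each neighbour is attempted at rate one.

### 1.4 Method

The guiding idea comes from the study of a depinned polymer by Caputo, Lacoin, Martinelli, Simenhaus and Toninelli [5]. The distances between the polymer's sign changes are heavy-tailed variables conditioned on their sum, as our occupation numbers are. The slow mode is an exchange between just two of them. It is a birth-and-death chain with weight $j^{-b}(M-j)^{-b}$, with $b=3/2$ in [5], and its crossing time is $M^{b+1}$ rather than the Arrhenius value $M^b$. The remaining modes are compared with a pairwise heat-bath dynamics, which can be coupled because of the heavy tails.

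We carry out this plan for a number of variables proportional to $M$; in [5] there are $O(\log M)$. Section 3 shows that only two large clusters ever coexist. Section 4 proves an averaging lemma that does not need reversibility. Section 5 lifts the birth-and-death chain to approximate eigenfunctions of $\mathcal L$, in the spirit of the resolvent method [10]. Section 6 adapts the heat-bath comparison.

Constants $C$ do not depend on $L$, which is always large. *Negligible* means smaller than every power of $1/n$. We write $\nabla a(j)=a(j+1)-a(j)$.

## 2. Preliminaries

### 2.1 One particle

For $u:V\to\mathbb R$, with the counting inner product, put
$$Qu(z)=\sum_wp(w-z)(u(w)-u(z)),\qquad D(u)=\langle u,-Qu\rangle=\tfrac12\sum_{z,w}p(w-z)(u(w)-u(z))^2 .$$
Note that $\sum_zQu(z)=0$.

For $y\in U\subset V$, let $h_y^U(z)$ be the probability that the $p$-walk from $z$ first meets $U$ at $y$. For $y\ne0$, let $c(y)\le1$ be the probability that the walk from $0$ reaches $y$ before returning to $0$. Sums involving $c$ omit $y=0$. Then
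$$Qh_y^{\{x,y\}}=c(y-x)(1_x-1_y),\qquad c(y)=c(-y).\tag{1}$$

**Lemma 3.**

(a) $c(y)\le C\bar cL/|y|$, where $|y|$ is the torus distance to $0$. Hence $\sum_yc(y)\le Cn\bar c\log n$.

(b) For uniform $y$, $c(y)/\bar c-\gamma(y/L)\to0$ in probability. Outside case A this also holds in mean.

(c) $(u(x)-u(y))^2\le R\,D(u)$, where $R=CL$, $C\log L$, $C$ for $d=1$, $d=2$, $d\ge3$ respectively.

*Proof.* On $[-\pi,\pi]^d$ we have $\operatorname{Re}(1-\hat p(q))\asymp|q|^2$ and $\operatorname{Im}\hat p(q)=v\cdot q+O(|q|^3)$. Fourier inversion and Cauchy–Schwarz give (c) with $R=Cn^{-1}\sum_{q\ne0}|q|^{-2}$. Here $q=2\pi m/L$ ranges over the dual torus. Solving (1) in Fourier variables gives
$$\frac1{c(y)}=\frac2n\sum_{q\ne0}(1-\cos q\cdot y)\,\psi(q),\qquad 0\le\psi(q)\le\frac{C|q|^2}{(v\cdot q)^2+|q|^4}.\tag{2}$$
If $v=0$, then $\psi(q)=2/(q\cdot\Sigma q)+O(1)$ and $\psi(q)\asymp|q|^{-2}$. We will use the identity
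$$\sum_{j\ne0}j^{-2}(1-\cos2\pi jt)=2\pi^2B(t).$$

*Case A.* We get $1/c(y)=2LB(y/L)/\Sigma+O(1)$. Together with $c\le1$, this proves (a) and (b).

*Case B.* Here $n^{-1}\sum\psi\sim\log L/(\pi\sqrt{\det\Sigma})$. By Parseval, the cosine term in (2) has bounded mean square in $y$. This gives convergence in probability. Also, $1/c(y)$ is comparable to the effective resistance of the nearest-neighbour torus, which is at least $C^{-1}\log(2+|y|)$. This gives (a).

*Cases C and D.* Part (a) is trivial. By Riemann sums and Parseval, the modes $|q|>\varepsilon$ contribute $2(2\pi)^{-d}\int_{|q|>\varepsilon}\psi+o(1)$ to (2), in mean square. If $d\ne2$, the remaining modes contribute $O(\varepsilon)$.

If $d=2$, then
$$\psi(2\pi m/L)/n\le C|m|^2/(L^2(v\cdot m)^2+|m|^4).$$
Sum first along a coordinate in which $v$ is nonzero. This shows that the shell $r\le|m|<2r$ contributes $O(1/r+r/L)$. So the modes $r\le|m|\le\varepsilon L$ contribute $O(1/r+\varepsilon)$. For fixed $m$, the quantity $\psi(2\pi m/L)/n$ tends to $0$ if $v\cdot m\ne0$, and to $1/(2\pi^2m\cdot\Sigma m)$ otherwise. Summing these limits gives the table.

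Outside case A, uniform integrability follows from $c\le 1$ or from (a). This gives convergence in mean. ∎

Define
$$\lambda_L(m)=\frac\Lambda{n\bar c}\sum_yc(y)\big(1-\cos(2\pi m\cdot y/L)\big).$$
By Lemma 3, $\lambda_L(m)\to\lambda(m)$ for each fixed $m$.

### 2.2 Equilibrium

Put $\alpha=\min(b/2,2)>1$, so that $\nu$ has a finite moment of order $\alpha$. Fix $\delta>0$ with $\alpha(1-\delta)>1$ and $2b\delta<b-2$. In particular $\delta<1/2$. Set
$$k=n^{1-\delta},\qquad K=\lceil n^{1-\delta/2}\rceil,\qquad k_r=k/(\log n)^{3r}.$$
There is $\varepsilon_0>0$ such that, for each fixed $r$, eventually $nk_r^{-\alpha}\le n^{-\varepsilon_0}$. Fix an integer $r_0\ge3$ with $\varepsilon_0r_0\ge2b+4$.

For any $h:V\to[0,1]$, the inequality
$$\Big|\sum_zh(z)\big(\eta_z1\{\eta_z\le k_r\}-\rho_c\big)\Big|\le k_r\log^2n\tag{3}$$
fails with negligible $\nu$-probability. This follows from Bernstein's inequality, because the sum has mean $O(nk_r^{1-\alpha})=o(k_r)$ and variance $O(nk_r^{2-\alpha})=o(k_r^2)$.

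Call a configuration on all but one or two sites *typical* if its entries are at most $k$ and its sum is within $k$ of $\rho_cn$. By (3) and a union bound, this has $\nu$-probability $1-o(1)$.

The $n$ events "$\eta$ is typical off $x$" are disjoint in $\Omega$. Their total $\nu$-mass is $(1+o(1))n\mathfrak aM^{-b}$. Hence $\mu\le Cn^{b-1}\nu$. Also, for every event $E$ not involving $\eta_x$,
$$\mu\big(\eta_x\ge M/(2r_0),\ E\big)\le C\nu(E)/n.\tag{4}$$

Let $\mathcal G_r$ be the set where at most $r$ sites exceed $k_r$. Let $\mathcal C$ be the set where (3) holds with $h=h_y^U1_{U^c}$, for all $2\le r\le r_0$, $|U|=r$ and $y\in U$. Union bounds give
$$\mu\big((\mathcal G_{r_0}\cap\mathcal C)^c\big)\le Cn^{-b-5}.\tag{5}$$

Put $S_y^U=\sum_zh_y^U(z)(\eta_z-\rho_c)$, so that $\sum_{y\in U}S_y^U=M$. If $\eta\in\mathcal C$, $|U|=r$ and $\eta\le k_r$ off $U$, then
$$|S_y^U-\eta_y|\le2k_r\log^2n\quad(y\in U),\qquad\text{and so}\qquad\max_U\eta\ge M/(2r).\tag{6}$$

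By (4)–(6), with $\mu$-probability $1-o(1)$ the configuration is typical off some site. Therefore
$$Z\sim n\mathfrak aM^{-b}.\tag{7}$$

### 2.3 Removing a particle

For a configuration $\xi$ of $N-1$ particles, put $\hat\mu(\xi)=\nu(\xi)/Z$ and $f_\xi(z)=f(\xi+1_z)$. Since $\mu(\xi+1_z)g(\xi_z+1)=\hat\mu(\xi)$, we have the standard identities (compare [3, 8])
$$\mu[f\,\mathcal LG]=\hat\mu[\langle f_\xi,QG_\xi\rangle],\qquad\mathcal E(f):=-\mu[f\mathcal Lf]=\hat\mu[D(f_\xi)].\tag{8}$$

## 3. Three large clusters never coexist

Let $\mathcal G=\mathcal G_2\cap\mathcal C$, and let $\tau$ be the exit time of $\eta(\cdot)$ from $\mathcal G$.

**Proposition 4.** $P_\mu(\tau\le T)\to0$ for every $T$.

*Proof.* Let $\tau_r$ be the exit time from $\mathcal G_r\cap\mathcal C$. We prove by downward induction on $r$ that $P_\mu(\tau_r\le T)\to0$ for every $T$. The total jump rate is at most $Cn\theta\le Cn^{b+2}$. So the case $r=r_0$ follows from (5) and stationarity.

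Assume the claim for some $r\ge3$, and write $l=k_{r-1}$. Let $\sigma$ be the exit time from $\mathcal G_{r-1}$. On $\{\sigma<\tau_r\}$, exactly $r$ sites exceed $l$ at time $\sigma$. Call this set $U$, and put
$$c_U=\bar c+\sum_{x\ne y\in U}c(y-x),\qquad t_U=\frac{\varepsilon l^2}{\theta c_U}\le1 .$$

Fix $y\in U$. The function $Qh_y^U$ vanishes off $U$, has sum zero, and is negative only at $y$. The number $-Qh_y^U(y)=D(h_y^U)$ is the probability of reaching $U\setminus\{y\}$ from $y$ before returning, so it is at most $c_U$. Consequently
$$\mathcal LS_y^U=\sum_{x\in U}(g(\eta_x)-1)\,Qh_y^U(x)=O(c_U/l)\qquad\text{while }\min_U\eta>l/2 .$$
The martingale part of $S_y^U(\eta(t))$ has predictable quadratic variation of rate at most $C\theta c_U$.

Let $\sigma'$ be the first time after $\sigma$ at which $\min_U\eta\le l/2$. Take $\varepsilon$ to be a small constant. By Doob's inequality, with conditional probability at least $1/2$, no $S_y^U$ moves by $l/4$ during $[\sigma,\sigma'\wedge(\sigma+t_U)]$.

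Suppose that this happens, and that $\sigma\le T$ and $\tau_r>T+1$. Throughout that closed interval all sites of $U$ exceed $k_r$, so no other site does. Thus (6) applies, with error $o(l)$, and it forces $\sigma'>\sigma+t_U$. The process therefore spends time at least $t_U$ in
$$E_U=\{\min_U\eta>l/2,\ \max_U\eta\ge M/(2r)\}.$$

By (4), $\mu(E_U)\le Cn^{-1}l^{(1-b)(r-1)}$. By Lemma 3, $\sum_{|U|=r}c_U\le Cn^r\bar c\log n$. Markov's inequality for occupation times gives
$$P_\mu(\sigma\le T,\ \sigma<\tau_r)\le2P_\mu(\tau_r\le T+1)+2(T+1)\sum_{|U|=r}\frac{\mu(E_U)}{t_U}.$$
Since $r\ge3$ and $nl^{1-b}\le1$, the last sum is at most
$$Cn^b(\log n)\,l^{-2}(nl^{1-b})^{r-1}\le n^{2-b+2b\delta+o(1)}\to0 .$$
This completes the induction. ∎

## 4. An averaging lemma

Fix a smooth nondecreasing function $s_0$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$s(a)=s_0(a/K),\qquad W(j)=\frac{s'(j)}{\nu(j)\sum_is'(i)} .$$
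Then $W$ is a probability density with respect to $\nu$, supported in $[K,2K]$. Also $\sum_is'(i)\to1$.

Let $\omega$ equal $0$ below $2M/3$, equal $1$ above $3M/4$, and be linear in between. Put $\tilde\omega(j)=\omega(j)Z/(n\nu(j))$. On $[0,N]$, both functions are bounded and have increments $O(1/n)$. By (7), $\tilde\omega(j)\to1$ when $j=M+o(n)$.

Given coefficients with $|\beta(x,y)|\le C\log n$, define
$$\Xi(\eta)=\frac1n\sum_{x\ne y}\beta(x,y)\,\tilde\omega(\eta_x)\,(W(\eta_y)-1).$$
The next lemma expresses that clusters of size about $K$ appear at their equilibrium frequency.

**Lemma 5.** We can write $\Xi=\Xi_1+\theta\mathcal LG_1$, where $\mu[|\Xi_1|]+\|G_1\|_\infty\to0$ uniformly in $\beta$.

*Proof.* We may assume that $\beta$ is real. Let $\mathcal L^*$ be the adjoint of $\mathcal L$ in $L^2(\mu)$. It suffices to prove that $\mu[f\Xi]\to0$ uniformly over all $f$ with
$$\|f\|_\infty\le1,\qquad\theta\mu[|\mathcal L^*f|]\le1.\tag{9}$$
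Indeed, Hahn–Banach then extends the functional $(f,\theta\mathcal L^*f)\mapsto\mu[f\Xi]$ to $L^\infty\oplus L^1$ with norm $o(1)$. The extension is represented by the required pair $(\Xi_1,G_1)\in L^1\oplus L^\infty$.

Fix $f$ satisfying (9). Note that $\mathcal E(f)\le1/\theta$.

**Step 1: reduction to a weighted gradient.** Fix $x$. Let $\mathsf E^x$ be expectation over independent variables $(\zeta_z)_{z\ne x}$ of law $\nu$. Complete $\zeta$ to configurations $\eta$ and $\xi$ by setting $\eta_x=N-\sum\zeta$ and $\xi_x=\eta_x-1$. Every integrand involving $f$ will vanish unless $\iota_x:=1\{\xi_x\ge M/2\}$ equals one. By the definition of $\tilde\omega$,
$$n\mu[\tilde\omega(\eta_x)\,\cdot\,]=\mathsf E^x[\omega(\eta_x)\,\cdot\,],\qquad n\hat\mu[\tilde\omega(\xi_x)\,\cdot\,]=\mathsf E^x[\omega(\xi_x)\,\cdot\,].\tag{10}$$
By (7), $n\hat\mu[\iota_x\,\cdot\,]\asymp\mathsf E^x[\iota_x\,\cdot\,]$ on nonnegative functions.

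Introduce the weight $\chi(j)=K\min(j+1,K)^b$. It satisfies
$$\sum_{j<2K}\frac1{\nu(j)\chi(j)}\le C,\quad\nu[\chi]\le CK^2,\quad\nu[(\nabla\chi)^2]\le CK^{b+1},\quad\sum_y\chi(\eta_y)\le CnK^b.\tag{11}$$
The last bound also holds for $\xi$. Since $\sum_x\iota_x\le C$, (8) gives
$$\frac1n\sum_x\mathsf E^x[\iota_xD(f_\xi)]\le\frac C\theta,\qquad\frac1{n^2}\sum_{x\ne y}\mathsf E^x[\iota_x\chi(\zeta_y)D(f_\xi)]\le\frac{CK^b}\theta.\tag{12}$$

Define
$$a_{xy}(j)=\mathsf E^x[\omega(\eta_x)f(\eta)\mid\zeta_y=j],\qquad d_{xy}(j)=\mathsf E^x[\omega(\xi_x)(f_\xi(y)-f_\xi(x))\mid\zeta_y=j].$$
Then $\nabla a_{xy}=d_{xy}+O(1/n)$. By (10),
$$\mu[f\Xi]=n^{-2}\sum_{x\ne y}\beta(x,y)\,\nu[(W-1)a_{xy}].$$
Subtract $a_{xy}(0)$ from $a_{xy}$, telescope, and use Cauchy–Schwarz with (11). This gives
$$|\nu[(W-1)a_{xy}]|\le C\nu[\chi d_{xy}^2]^{1/2}+CK/n+CK^{1-b}.$$
The left side is also at most $2$. So it is enough to prove, for some $\varepsilon>0$, that
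$$n^{-2}\sum_{x\ne y}\nu[\chi d_{xy}^2]\le Cn^{-\varepsilon},\tag{13}$$
where $O(n)$ pairs may be omitted from the sum.

By Lemma 3(c), Jensen's inequality and (12), the left side of (13) is at most $CR\bar c\,(K/n)^b$. We have $R\bar c\le C\log n$ unless $d=1$ and $v\ne0$. Only that case remains.

**Step 2: the driven ring.** Now $\theta=n^b$. By reflection, assume $v>0$. Let $r_p$ be the range of $p$, and put
$$D_z(u)=\max_{|w-z|\le r_p}(u(w)-u(z))^2 .$$
Since the support of $p$ generates $\mathbb Z$, we have $\sum_zD_z(u)\le CD(u)$.

Omit the pairs at distance at most $4r_p$. For each remaining pair, label the ring $0,\dots,n-1$ so that $x=0$. Write $\mathsf E=\mathsf E^0$, and let $\mathsf E_y$ be conditional expectation given $\zeta_1,\dots,\zeta_y$. Set
$$h=\mathsf E_y[\omega(\eta_0)f(\eta)],\qquad u(z)=\mathsf E_y[\omega(\xi_0)f_\xi(z)].$$
Both are bounded by $1$. We have $h(\zeta+1_z)=u(z)$ for $1\le z\le y$, and $h=u(0)+O(1/n)$. Let $\tilde u$ equal $u$ on $[1,y]$ and equal $h$ elsewhere. We claim that
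$$\langle u,-Q\tilde u\rangle\ge\tfrac v4(u(y)-u(0))^2-C\big(D_0(u)+D_y(u)+n^{-2}\big).\tag{14}$$

To prove this, subtract $h$ from $u$ and $\tilde u$, which changes neither side. Then $u(0)=O(1/n)$ and
$$\langle u,-Q\tilde u\rangle=D(\tilde u)-\sum_{z\notin[1,y],\ w\in[1,y]}p(w-z)u(z)u(w).$$
Let $v_\pm=\sum_{j>0}jp(\pm j)$. The pairs straddling the cut $(y,y+1)$ contribute $\frac12(v_++v_-)u(y)^2$ to $D(\tilde u)$, and $v_-u(y)^2$ to the sum. The errors are $O(|u(y)|D_y(u)^{1/2}+D_y(u))$. The pairs straddling $(0,1)$ contribute $O(D_0(u)+n^{-2})$ to the sum. All other terms of $D(\tilde u)$ are nonnegative. Since $v_+-v_-=v$, (14) follows.

Now apply (8) to
$$G_{0y}(\eta)=\tilde\omega(\eta_0)\,\chi(\eta_y)\,h(\eta_1,\dots,\eta_y).$$
With $\chi$ and $\nabla\chi$ evaluated at $\zeta_y$, we have the exact identity
$$(G_{0y})_\xi=\tilde\omega(\xi_0)\chi\,\tilde u+\tilde\omega(\xi_0)(\nabla\chi)\,u(y)1_y+\nabla\tilde\omega(\xi_0)\,\chi h\,1_0 .$$
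By (10), the first term contributes $n^{-1}\mathsf E[\chi\langle u,Q\tilde u\rangle]$ to $\mu[f\mathcal LG_{0y}]$. For the other two terms, use $|\langle f_\xi,Q1_z\rangle|\le D_z(f_\xi)^{1/2}$. By Jensen's inequality, $D_z(u)\le C\,\mathsf E_y[\iota_0D(f_\xi)]$. Finally, $d_{0y}(\zeta_y)=\mathsf E[u(y)-u(0)\mid\zeta_y]$. Combining these facts with (14) gives
$$C^{-1}\nu[\chi d_{0y}^2]\le n\mu[|G_{0y}\mathcal L^*f|]+\mathsf E[\iota_0\chi D(f_\xi)]+\frac{\nu[\chi]}{n^2}+\mathsf E[\iota_0|\nabla\chi|D_y(f_\xi)^{1/2}].$$

Sum over pairs and divide by $n^2$. The four terms are bounded as follows.

- The first is at most $C(K/n)^b$, by (9) and the pointwise bound $\sum_{x,y}|G_{xy}|\le CnK^b$.
- The second is at most $C(K/n)^b$, by (12).
- The third is at most $C(K/n)^2$, by (11).
- The fourth is at most $C(K^{b+1}/(n\theta))^{1/2}=C(K/n)^{(b+1)/2}$. This uses Cauchy–Schwarz, (11), $\sum_yD_y\le CD$ and (12).

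This proves (13). ∎

## 5. Proof of Theorem 1

### 5.1 Approximate eigenfunctions

Let $e_m(x)=e^{2\pi im\cdot x/L}$.

**Proposition 6.** For each fixed $m$ there are functions $\Phi_m$ with $\|\Phi_m\|_\infty\le C$ such that
$$\max_{\mathcal G\cap\mathcal W}|\Phi_m-e_m(X)|\to0,\qquad\mu[|\mathcal R_m|]\to0,$$
where $\mathcal R_m=1_{\mathcal G}\,(\theta\mathcal L+\lambda_L(m))\Phi_m$. Outside case A, this holds uniformly in $m$.

*Proof.* Put
$$\beta(x,y)=\Lambda\,\frac{c(y-x)}{\bar c}\,(e_m(y)-e_m(x)).$$
By Lemma 3, $|\beta|\le C\log n$ and $n^{-1}\sum_y|\beta(x,y)|\le C$, with the stated uniformity. By the symmetry of $c$,
$$n^{-1}\sum_y\beta(x,y)=-\lambda_L(m)e_m(x).$$

Define $H:\mathbb R\to[0,1]$ to be $0$ on $(-\infty,0]$ and $1$ on $[M,\infty)$, with
$$H'(a)=J^{-1}a^b(M-a)^bs(a)s(M-a)\qquad(0\le a\le M).$$
The normalising constant satisfies $J\sim I_bM^{2b+1}$, and $H(a)+H(M-a)=1$. Apart from the cutoffs, $H$ is the scale function of the two-cluster chain.

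**Step 1: an exact lift.** Fix $x\ne y$ and write $h=h_y^{\{x,y\}}$. Mark each particle at $z$ independently with probability $h(z)$. Let $A$ be the number of marked particles minus $\rho_c\sum_zh(z)$, and set
$$\Psi_{xy}(\eta)=\mathbf E_\eta H(A),$$
where $\mathbf E_\eta$ averages over the marks. Complementing the marks shows that $\Psi_{xy}+\Psi_{yx}=1$. The mean of $A$ is $S_y^{\{x,y\}}$. By Hoeffding's inequality, deviations larger than $k/2$ have negligible probability.

Adding one particle gives
$$(\Psi_{xy})_\xi(z)=\mathbf E_\xi H(A)+h(z)\,\mathbf E_\xi\nabla H(A).$$
Particles at $y$ are always marked and particles at $x$ never are. So (1) yields
$$\mathcal L\Psi_{xy}(\eta)=c(y-x)\,\mathbf E_\eta\big[g(\eta_x)\nabla H(A)-g(\eta_y)\nabla H(A-1)\big].\tag{15}$$

**Step 2: the generator on $\mathcal G$.** Define
$$F=e_m(X)\Psi_{YX}+e_m(Y)\Psi_{XY}=e_m(X)+(e_m(Y)-e_m(X))\Psi_{XY}.$$
Fix $\eta\in\mathcal G$ and write $j=\eta_Y$. By (6), $|\eta_X+j-M|\le k$. Also, for the pair $(X,Y)$, we have $|A-j|\le k$ except with negligible probability. In particular, $F-e_m(X)\to0$ uniformly on $\mathcal G\cap\mathcal W$.

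Suppose first that $j\le k$. Then (3) gives $S_y^{\{X,y\}}\le3k$ for every $y\ne X$. One jump changes these means by at most $1$ and does not change $X$. Since $H=0$ below $K$, the value $\mathcal LF(\eta)$ is negligible.

Suppose next that $j>k$. All sites other than $X,Y$ hold at most $k_2$ particles, so one jump cannot change the unordered pair $\{X,Y\}$. Since $F$ is symmetric in this pair, (15) computes $\mathcal LF(\eta)$. The result is negligible if $j<K/2$.

For $j\ge K/2$, use the bounds $|H^{(i)}(a)|\le Ca^{b+1-i}n^{-b-1}$, valid for $1\le i\le3$ and $0<a\le2M/3$. By Taylor's formula, the expectation in (15) equals
$$H''(j)+\Big(\frac b{M-j}-\frac bj\Big)H'(j)+O(kj^{b-2}n^{-b-1}).$$
The first two terms add up to
$$J^{-1}j^b(M-j)^bs'(j)=(1+o(1))\,\Lambda n^{-b-1}W(j).$$

Thus, everywhere on $\mathcal G$,
$$\theta\mathcal LF=\frac{\beta(X,Y)}n\Big[(1+o(1))W(j)+O(kj^{b-2})1\{j\ge K/2\}\Big]+o(1).\tag{16}$$
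By (4), $\mu(\mathcal G,\,X=x,\,\eta_y=j)\le C\nu(j)/n$. Hence $n^{-1}\beta(X,Y)W(\eta_Y)1_{\mathcal G}$ is bounded in $L^1(\mu)$. The errors in (16) have $L^1$ norm at most
$$o(1)+Ck\sum_{j\ge K/2}j^{-2}=o(1).$$

**Step 3: averaging.** On $\mathcal G$, the definition of $\Xi$ reduces to
$$\Xi=\tilde\omega(\eta_X)\big[n^{-1}\beta(X,Y)W(\eta_Y)+\lambda_L(m)e_m(X)\big].$$
There $\tilde\omega(\eta_X)=1+o(1)$ whenever $\eta_Y\le2K$, an event of probability $1-o(1)$. Comparing with (16) gives
$$\mu\big[1_{\mathcal G}\,|\theta\mathcal LF+\lambda_L(m)e_m(X)-\Xi|\big]\to0 .$$
Take $\Phi_m=F-G_1$, with $G_1$ from Lemma 5. ∎

### 5.2 Convergence

Outside case A, put
$$\mathcal R_*=\frac1n\sum_{m\in V}\big(|\mathcal R_m|+|\lambda_L(m)-\lambda_\infty|\big).$$
The mean of $\lambda_L(m)$ over $m\in V$ tends to $\lambda_\infty$ by Lemma 3(b). By Parseval, its variance is $\Lambda^2(n\bar c)^{-2}\sum c(y)^2\to0$. Hence $\mu[\mathcal R_*]\to0$.

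For $T\in\mathbb N$, consider the functions of $\eta$ given by
$$P_\eta(\tau\le T)\qquad\text{and}\qquad E_\eta\int_0^T|\mathcal R|(\eta(t))\,dt,$$
where $\mathcal R$ is $1_{\mathcal W^c}$, some $\mathcal R_m$, or (outside case A) $\mathcal R_*$. This is a countable family. Each member tends to $0$ in $L^1(\mu)$, by Propositions 4 and 6 and stationarity. Markov's inequality and a diagonal argument give sets $\mathcal S\subset\mathcal W\cap\mathcal G$, with $\mu(\mathcal S)\to1$, on which each member tends to $0$ uniformly.

Start the process in $\mathcal S$. The claim about time spent outside $\mathcal W$ holds by construction. In particular, $\mathsf T(t)-t\to0$ locally uniformly in probability.

By Dynkin's formula,
$$e^{\lambda_L(m)(t\wedge\tau)}\Phi_m(\eta(t\wedge\tau))-\int_0^{t\wedge\tau}e^{\lambda_L(m)r}\mathcal R_m(\eta(r))\,dr\tag{17}$$
is a martingale. On bounded time intervals, its first term is bounded and the supremum of its second term tends to $0$ in mean.

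Let $\sigma\le T$ be a stopping time of the time-changed filtration $\hat{\mathcal F}$, and let $t\le T$. Apply optional stopping at $\mathsf T(\sigma)\wedge(2T+1)$ and $\mathsf T(\sigma+t)\wedge(2T+1)$. With probability $1-o(1)$, both times precede $\tau$ and both configurations lie in $\mathcal G\cap\mathcal W$. Therefore
$$E\Big|E\big[e_m(\hat X_{\sigma+t}-\hat X_\sigma)\mid\hat{\mathcal F}_\sigma\big]-e^{-\lambda(m)t}\Big|\to0,\tag{18}$$
uniformly in $\sigma$ and $t$.

For deterministic $\sigma$, (18) identifies the finite-dimensional limits. Now take $t=t_L\to0$ and let $m$ run over the coordinate vectors. Then (18) shows that $(\hat X_{\sigma+t_L}-\hat X_\sigma)/L\to0$ in probability. This is Aldous's tightness criterion [6], so part 1 follows.

For part 2, let $x=\hat X_0$ and $\Phi=n^{-1}\sum_{m\in V}\overline{e_m(x)}\,\Phi_m$. Then $\Phi=1\{X=x\}+o(1)$ on $\mathcal G\cap\mathcal W$, and $|(\theta\mathcal L+\lambda_\infty)\Phi|\le C\mathcal R_*$ on $\mathcal G$. Let $\sigma_1$ be the first jump time of $\hat X$. Stopping the analogue of (17) at $\mathsf T(\sigma_1\wedge t)\wedge(t+1)$ gives
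$$e^{\lambda_\infty t}P(\sigma_1>t)\to1 .$$

Finally, under $P_\mu$ the configuration at any fixed time lies in $\mathcal G\cap\mathcal W$ with probability $1-o(1)$. Using (17) at deterministic times gives (18) for $X(\eta(t))$. This proves the last assertion. ∎

## 6. Proof of Theorem 2

Let $p$ be symmetric. Then $\mu$ is reversible and $R\le C/\bar c$. Put
$$\Omega_x=\{\eta:\eta_x=\max\eta\},\qquad\bar f(x)=\mu[f\mid\Omega_x],\qquad\mathcal V(f)=\sum_x\mu[(f-\bar f(x))^2;\Omega_x].$$

### 6.1 Relaxation with the maximum fixed

**Proposition 7.** $\mathcal V(f)\le Cn^2R\,\mathcal E(f)$ for every $f$.

*Proof.* Fix $x$ and put $\varepsilon=(\rho-\rho_c)/6$. On $\Omega_x$, consider the probability
$$\tilde\mu(\eta)\propto(\eta_x+j_0)^{-b}\prod_{y\ne x}\nu(\eta_y),$$
where $j_0$ is a large constant. It is within constant factors of $\mu(\cdot\mid\Omega_x)$.

Let $\Pi_y$ be the heat-bath update of the pair $\{x,y\}$ under $\tilde\mu$. If $\eta_x+\eta_y=\ell$, it draws the new value of $\eta_y$ from the law
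$$\pi(j)\propto\nu(j)\Big(1-\frac j{\ell+j_0}\Big)^{-b},\qquad0\le j\le j_{\max}.$$
Here $j_{\max}\le\ell/2$ is imposed by the constraint $\Omega_x$. On this range,
$$\frac{\nu(j)}{1+C/(\ell+j_0)}\le\pi(j)\le C\nu(j).\tag{19}$$
The mean of $\pi$ increases if $j_{\max}$ is replaced by $\lfloor(\ell+j_0)/2\rfloor$. After that replacement it tends to $\rho_c$ as $\ell+j_0\to\infty$, by dominated convergence. Choose $j_0$ so that the mean is always at most $\rho_c+\varepsilon$.

**Step 1: two sweeps couple.** Order the sites other than $x$. Let $P$ be the sweep that applies each $\Pi_y$ in turn. Let $\mathcal T$ be the set of sequences $\zeta=(\zeta_y)_{y\ne x}$ such that
$$\sum_{y\in I}\zeta_y\le(\rho_c+\varepsilon)|I|+\varepsilon n\qquad\text{for every interval }I\text{ of the order}.$$

The values drawn during a sweep have conditional means at most $\rho_c+\varepsilon$ and bounded conditional moments of order $\alpha$. By Burkholder's inequality, the maximum of their compensated partial sums is $O(n^{1/\alpha})$ in $L^\alpha$. So one sweep lands in $\mathcal T$ with probability $1-o(1)$, uniformly in the starting point. For the same reason, $\nu(\mathcal T)\to1$.

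Let $\zeta,\zeta'\in\mathcal T$. A prefix of $\zeta'$ followed by the complementary suffix of $\zeta$ has sum at most $(\rho_c+3\varepsilon)n$ and entries at most $2\varepsilon n$. It therefore defines a configuration in $\Omega_x$ with $\eta_x>2\varepsilon n$. By (19),
$$P(\zeta,\zeta')\ge(1+C/n)^{-n}\nu(\zeta').$$
Thus all rows of $P^2$ dominate a common measure of mass $C^{-1}$.

It follows that the self-adjoint kernel $P^2(P^2)^*$ contracts oscillations by the factor $1-C^{-1}$. Its nontrivial eigenvalues obey the same bound. Hence $\operatorname{Var}_{\tilde\mu}f\le C\|f-P^2f\|^2$, with the norm of $L^2(\tilde\mu)$.

For an orthogonal projection $\Pi$, Pythagoras gives $\|f-\Pi u\|^2\le\|f-\Pi f\|^2+\|f-u\|^2$. Iterating this along $P^2$ yields
$$\operatorname{Var}_{\tilde\mu}f\le C\sum_{y\ne x}\|f-\Pi_yf\|^2.\tag{20}$$

**Step 2: comparison with single jumps.** For any sequence $u$ we have $(u(j)-u(0))^2\le j\sum_{i<j}(\nabla u(i))^2$. Since $b>2$, this gives
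$$\sum_{j\le j_{\max}}(j+1)^{-b}(u(j)-u(0))^2\le C\sum_{j<j_{\max}}(j+1)^{2-b}(\nabla u(j))^2 .$$

Apply this to each term of (20), using (19). Each increment has the form $f_\xi(y)-f_\xi(x)$ with $\xi_x=\max\xi$. Also $\mu(\xi+1_x)\le C\hat\mu(\xi)$. By Lemma 3(c),
$$\mathcal V(f)\le CR\,\hat\mu\Big[\#\{x:\xi_x=\max\xi\}\sum_y(\xi_y+1)^2\,D(f_\xi)\Big].$$
Finally,
$$\#\{x:\xi_x=\max\xi\}\cdot(\max\xi+1)\le N+n .$$
So the factor multiplying $D(f_\xi)$ is at most $(N+n)^2$. ∎

On the subspace $\{\bar f\equiv0\}$, which has codimension at most $n$, Proposition 7 gives
$$\mu[f^2]\le\mathcal V(f)\le Cn^{2-b}\theta\mathcal E(f).$$
The min–max principle proves the second assertion of Theorem 2.

### 6.2 The constant

For a pair $\{x,y\}$, let $\mathcal B_{xy}$ be the set of typical configurations $\zeta$ on the other sites. Put $\ell=N-\sum\zeta$, so that $|\ell-M|\le k$. For $0\le j<\ell$, let $\xi^j=\zeta+j1_y+(\ell-1-j)1_x$. Then
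$$\Delta_{xy}(\zeta):=f(\zeta+\ell1_y)-f(\zeta+\ell1_x)=\sum_{j<\ell}\big(f_{\xi^j}(y)-f_{\xi^j}(x)\big).$$

Give $\xi^j$ the weight $w_j=\min\{1,(j+1)/K,(\ell-j)/K\}^b$. By (7) and a Riemann sum,
$$\sum_{j<\ell}\frac Z{w_j\,\nu(j)\,\nu(\ell-1-j)}\sim\frac{nI_bM^{b+1}}{\mathfrak a}\sim\frac{n^{b+2}}\Lambda .$$
The Dirichlet principle gives $c(y-x)(u(x)-u(y))^2\le D(u)$. So Cauchy–Schwarz yields
$$\frac{\Lambda c(y-x)}{n^{b+2}}\,\nu[\Delta_{xy}^2;\mathcal B_{xy}]\le(1+o(1))\sum_{\zeta\in\mathcal B_{xy}}\sum_{j<\ell}w_j\,\hat\mu(\xi^j)D(f_{\xi^j}).\tag{21}$$

Sum (21) over unordered pairs. We claim that each $\xi$ receives total weight at most $1$. A contributing pair contains every site where $\xi$ exceeds $k$, and there is at least one such site. If there are two, the pair is unique. If there is one, the total weight is at most
$$K^{-b}\sum_{y:\,\xi_y\le k}(\xi_y+1)^b\le Cnk^{b-1}K^{-b}=o(1).$$
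So the right sides of (21) sum to at most $(1+o(1))\mathcal E(f)$.

On $\mathcal B_{xy}$ we have $\nu(\zeta)\le Cn\,\mu(\zeta+\ell1_x)$. Hence
$$\nu\big[(f(\zeta+\ell1_x)-\bar f(x))^2;\mathcal B_{xy}\big]\le Cn\,\mu[(f-\bar f(x))^2;\Omega_x],$$
and likewise for $y$. Define
$$\bar{\mathcal E}=\frac\Lambda{n^{b+2}}\sum_{\{x,y\}}c(y-x)(\bar f(y)-\bar f(x))^2 .$$
Since $\nu(\mathcal B_{xy})\to1$, Minkowski's inequality and Lemma 3(a) give
$$\bar{\mathcal E}^{1/2}\le(1+o(1))\mathcal E(f)^{1/2}+C\big(\theta^{-1}\mathcal V(f)\log n\big)^{1/2}.$$
By Proposition 7 and $b>2$, it follows that $\bar{\mathcal E}\le(1+o(1))\mathcal E(f)$, uniformly in $f$.

Subtract a constant from $f$ so that $\sum_x\bar f(x)=0$. Fourier expansion gives
$$\theta\bar{\mathcal E}\ge\min_{m\in V\setminus\{0\}}\lambda_L(m)\cdot\frac1n\sum_x\bar f(x)^2 .$$
The maximum of $\eta$ is unique with probability $1-o(1)$. By (5) and (6), it is attained more than $r_0$ times with probability $o(1/n)$. Thus $n\mu(\Omega_x)\to1$, and
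$$\operatorname{Var}_\mu f\le\sum_x\mu[f^2;\Omega_x]=\mathcal V(f)+\frac{1+o(1)}n\sum_x\bar f(x)^2\le\Big(o(1)+\frac{1+o(1)}{\min_{m\ne0}\lambda_L(m)}\Big)\theta\mathcal E(f).$$

It remains to check that $\min_{m\in V\setminus\{0\}}\lambda_L(m)\to\lambda_*$. For $d\ge2$ the function $\gamma$ is constant, and Lemma 3(b) gives $\lambda_L(m)\to\Lambda\gamma$ uniformly in $m\ne0$.

For $d=1$ we have $c(y)\ge C^{-1}/|y|$. Summation by parts over $L/m\le y\le L/2$ gives $\lambda_L(m)\ge C^{-1}\log m-C$ for $1\le m\le L/2$. So only bounded $m$ matter. For these,
$$\lambda_L(m)\to\Lambda\Sigma\int_0^{2\pi m}\frac{1-\cos t}{t}\,dt,$$
which is smallest at $m=1$. Hence $\liminf\theta\cdot\mathrm{gap}\ge\lambda_*$.

For the reverse inequality, fix $m\ne0$. We have $\mu[e_m(X)]\to0$ by translation invariance and the asymptotic uniqueness of the maximum. By the spectral theorem and Theorem 1,
$$e^{-\theta\cdot\mathrm{gap}}+o(1)\ge E_\mu\big[\overline{e_m(X(\eta(0)))}\,e_m(X(\eta(1)))\big]\to e^{-\lambda(m)} .$$
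Therefore $\limsup\theta\cdot\mathrm{gap}\le\lambda_*$. ∎

## References

1. I. Armendáriz, M. Loulakis, *Thermodynamic limit for the invariant measures in supercritical zero range processes*, Probab. Theory Related Fields 145 (2009).
2. I. Armendáriz, S. Grosskinsky, M. Loulakis, *Metastability in a condensing zero-range process in the thermodynamic limit*, Probab. Theory Related Fields 169 (2017); arXiv:1507.03797.
3. J. Beltrán, C. Landim, *Metastability of reversible condensed zero range processes on a finite set*, Probab. Theory Related Fields 152 (2012).
4. A. Bovier, R. Neukirch, *A note on metastable behaviour in the zero-range process*, in Singular Phenomena and Scaling in Mathematical Models, Springer (2014).
5. P. Caputo, H. Lacoin, F. Martinelli, F. Simenhaus, F. L. Toninelli, *Polymer dynamics in the depinned phase: metastability with logarithmic barriers*, arXiv:1007.4470.
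6. D. Aldous, *Stopping times and tightness*, Ann. Probab. 6 (1978).
7. C. Godrèche, J. M. Luck, *Dynamics of the condensate in zero-range processes*, J. Phys. A 38 (2005); arXiv:cond-mat/0505640.
8. J. Hermon, J. Salez, *A version of Aldous' spectral-gap conjecture for the zero range process*, Ann. Appl. Probab. 29 (2019).
9. C. Landim, *Metastability for a non-reversible dynamics: the evolution of the condensate in totally asymmetric zero range processes*, Comm. Math. Phys. 330 (2014).
10. C. Landim, D. Marcondes, I. Seo, *A resolvent approach to metastability*, arXiv:2102.00998.
11. I. Seo, *Condensation of non-reversible zero-range processes*, Comm. Math. Phys. 366 (2019).
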